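\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\DeclareMathOperator*{\avg}{avg}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}
\title[The Hilbert--Carleson operator along the parabola]{On the boundedness of the polynomial bilinear Hilbert--Carleson operator along the parabola}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $L^p(\R)\times L^q(\R)\to L^r(\R)$ bounds, for all $1<p,q<\infty$ and $\frac1r=\frac1p+\frac1q$, for the bilinear Hilbert transform along the parabola, maximally modulated by all real polynomials of a given degree. The linear and quadratic terms, which resonate with the curve, are included.
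\end{abstract}
\maketitle

\section{\bf Introduction}

This paper establishes Lebesgue space bounds for the operator
$$\mathcal C_d(f,g)(x):=\sup_{\deg Q\le d}\ \sup_{0<\ep<R}\Big|\int_{\ep<|t|<R}f(x-t)\,g(x-t^2)\,e(Q(t))\,\frac{dt}{t}\Big|,$$
where $e(y)=e^{2\pi iy}$ and $Q$ runs over all real polynomials of degree at most $d$.

Two theories meet in this operator. For $Q=0$ it is the bilinear Hilbert transform along the parabola. This was bounded from $L^2\times L^2$ to $L^1$ by Li \cite{Li} and by Lie \cite{L1}, and in the range $r>\frac12$ by Li and Xiao \cite{LX}. Without $g$ it is the polynomial Carleson operator, treated by Carleson \cite{Ca} for linear phases, by Stein and Wainger \cite{SW} for phases with no linear term, and by Lie \cite{L2} in general.

The combination of the two was first studied by Benea, Bernicot, Lie and Vitturi \cite{BBLV}, for a flat curve. The result closest to ours is that of B\'enyi, Hu and Lie \cite{BHL}. They obtained the range $r>\frac12$ for the curve $(t^{\alpha_1},t^{\alpha_2})$ and the one-parameter family of phases $\lambda t^{\alpha_3}$, provided that the three exponents are distinct. For the parabola this excludes the \emph{resonant} phases $\lambda t$ and $\lambda t^2$, which create modulation symmetries. To our knowledge no bound was known for them, or for a supremum over all polynomials. The linear counterpart of the problem was posed by Pierce and Yung \cite{PY}; see \cite{HL} for its history and for the obstacles that resonances cause there.

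Our proof rests on the main idea of \cite{L1}. There, one input is cut into wave packets at a scale where the phase becomes linear, so that the variables separate while the oscillation survives. Curvature then restricts which packets can interact, and the outcome is a power gain in the size $\La$ of the phase. For $\mathcal C_d$ the symmetries rule out such a gain. We use the same discretization to show that they are the only obstruction: a phase of size $\La$ can contribute only if it lies within $\La^{1-\gamma}$ of a symmetry. The relations between the frequencies of interacting packets are solved by a sum-product argument. Iterating in $\La$, we describe the large values of all dyadic pieces of $\mathcal C_d$ at once.

Several other ideas are borrowed. The passage from local frequencies to a sublevel set problem appears in \cite{CDR,Ch,HuL}. The summation over scales follows the plan of \cite{Ca}, in which the phases are selected according to the input functions. The Appendix uses differencing as in \cite{Go,Pe}, a restriction device of Ruzsa and Gowers \cite{Go}, the ring closure argument of \cite{BKT}, and Hyers' stability argument \cite{Hy}.

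\medskip
\noindent\textbf{Notations}: Constants may depend on $d$. We write $J_r(x)$ for the dyadic interval of length $2^r$ containing $x$, and $kJ$ for the concentric dilate of $J$. The conditional expectation on intervals of length $2^r$ is $\E_r$, and $D_r=\E_r-\E_{r+1}$. The uncentered Hardy--Littlewood operator is $M$. For polynomials we put
$$\|Q\|_s:=\sum_{k\ge1}\frac{|Q^{(k)}(0)|}{k!}2^{ks},\qquad \|\Phi\|_J:=\sup_J\Phi-\inf_J\Phi,$$
so that $\|Q\|_{s-1}\le\frac12\|Q\|_s$. Selections that depend on a parameter can always be made from a countable dense set, and we take them measurable.

\section{\bf Main Result}

\noindent\textbf{Main Theorem.} \textit{Let $d\ge1$, $1<p,q<\infty$ and $\frac1r=\frac1p+\frac1q$. Then}
$$\|\mathcal C_d(f,g)\|_{r}\lesssim_{d,p,q}\|f\|_p\,\|g\|_q .$$

\medskip
\noindent\textbf{Observations.}

1) The operator is unchanged if $f$ is multiplied by a polynomial phase of degree at most $d$, and $g$ by one of degree at most $d/2$. Already for $d=1$ there is a quadratic symmetry, namely $(f,g)\mapsto(e(cx^2)f,\,e(cx)g)$.

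2) By dilation and reflection, the same bound holds for each curve $(t,\delta t^2)$, $\delta\ne0$. Letting $\delta\to0$ recovers the polynomial Carleson theorem on $\R$. That theorem is not used below.

3) Apart from textbook facts we use three results: the maximal theorem of \cite{LX}, the smoothing inequality of \cite{CDR}, and the Balog--Szemer\'edi--Gowers theorem. Each is stated where it is needed.

\medskip
For $f,g\in C_0^\infty$ the principal values exist at every point. By density we therefore obtain the following.

\medskip
\noindent\textbf{Corollary.} \textit{Let $f\in L^p(\R)$ and $g\in L^q(\R)$, with $1<p,q<\infty$. For almost every $x$, the integral $\mathrm{p.v.}\int f(x-t)g(x-t^2)e(Q(t))\frac{dt}t$ exists for all real polynomials $Q$ simultaneously.}

\section{\bf The analysis of the operator}

\noindent\textbf{3.1. Dyadic pieces.} We may assume that $d$ is even. Write $1/t=\sum_{s\in\mathbb Z}K_s(t)$, where $K_s(t)=2^{-s}K(2^{-s}t)$ and $K$ is smooth, odd and supported in $\frac14<|t|<1$. Set
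\begin{gather*}
T^Q_s(f_1,f_2)(x):=\int f_1(x-t)f_2(x-t^2)\,e(Q(t))K_s(t)\,dt,\\
\M(f_1,f_2)(x):=\sup_{R>0}\frac1R\int_{|t|<R}|f_1(x-t)f_2(x-t^2)|\,dt .
\end{gather*}
By \cite{LX}, $\M$ maps $L^p\times L^q$ to $L^r$ for all $1<p,q<\infty$. It controls the difference between sharp and smooth truncations. Hence it suffices to bound the bilinear operator
$$U(f_1,f_2)(x):=\sum_{s=s_-(x)}^{s_+(x)}T_s^{Q_x}(f_1,f_2)(x)$$
uniformly in the integer $S$ and in the measurable functions $Q_x$ and $-S\le s_-(x)\le s_+(x)\le S$, each taking finitely many values. All scales $s$ below lie in $[-S,S]$.

By multilinear interpolation \cite{GK}, restricted weak type estimates for all $1<p,q<\infty$ are enough. We therefore assume
$$|f_i|\le\one_{F_i},\quad F_i\text{ bounded},\qquad \nu:=|F_1|+|F_2| .$$

At scale $s$, the function $f_i$ is evaluated only on $3J_{is}(x)$. We define the \emph{wide} index $w$ and the \emph{narrow} index $n$ by $(w,n)=(2,1)$ if $s\ge0$ and $(w,n)=(1,2)$ if $s<0$. Thus $ws-ns=|s|$.

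Let $\V_i$ be the space of real polynomials of degree at most $d/i$. For $\Phi=(\Phi_1,\Phi_2)\in\V_1\times\V_2$ put $\Phi^x(t):=\Phi_1(x-t)+\Phi_2(x-t^2)$. Then
\begin{gather*}
T_s^Q\big(e(\Phi_1)f_1,e(\Phi_2)f_2\big)(x)=T_s^{Q+\Phi^x}(f_1,f_2)(x),\\
\|\Phi^x\|_s\lesssim\|\Phi_1\|_{J_s(x)}+\|\Phi_2\|_{J_{2s}(x)} .
\end{gather*}

We use two standard facts about a polynomial $P$ of degree at most $D$. The first is the Remez inequality: $\sup_J|P|\lesssim_D(|J|/|E|)^D\sup_E|P|$ for $E\subset J$. The second is van der Corput's estimate. If $\psi$ is supported in $5J$, $|\psi|\le1$, and $\psi$ has total variation at most $\La\ge1$, then
\begin{equation}\label{vdc}
\Big|\int e(P)\psi\Big|\lesssim_D|J|\,\big(\La/\|P\|_J\big)^{1/D}.
\end{equation}

\medskip
\noindent\textbf{3.2. Smoothing.} Theorem 5 of \cite{CDR} states that, for some $\sigma>0$ and every $\zeta\in C_0^\infty(\R^2\times(\R\setminus\{0\}))$,
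$$\Big\|\int u_1(x+t,y)\,u_2(x,y+t^2)\,\zeta(x,y,t)\,dt\Big\|_{L^1(\R^2)}\lesssim_\zeta\|u_1\|_{H^{(-\sigma,0)}}\|u_2\|_{H^{(0,-\sigma)}} .$$
We may take $\sigma<\frac12$. Put $\|f\|_{(a)}^2:=\int|\hat f(\xi)|^2(1+|a\xi|)^{-2\sigma}d\xi$. Apply the inequality to smooth cutoffs of $f(X-ax-by)$ and $g(X-ax-by)$, and integrate in $X\in\R$. A general amplitude in $t$ is handled by Fourier inversion, since a factor $e(\lambda t)$ can be absorbed in $f$ at the cost $(1+|\lambda|)^\sigma$. We obtain, uniformly in $a,b>0$,
\begin{equation}\label{sm}
\Big\|\sup_{\zeta}\Big|\int f(x-at)\,g(x-bt^2)\,\zeta(t)\,dt\Big|\Big\|_1\lesssim\|f\|_{(a)}\|g\|_{(b)},
\end{equation}
where $\zeta$ runs over the functions supported in $\frac14\le|t|\le1$ with $\|\zeta\|_{C^2}\le1$. This is a Sobolev form, for the parabola, of the scale type decay in \cite{L1}.

\medskip
\noindent\textbf{3.3. Oscillation of the inputs.} Let $\alpha^m_rf(x)$ and $\beta_r^mf(x)$ be the $L^2$ and the $L^1$ average, over $y\in3J_r(x)$, of $|\E_{r-m}f(y)-\E_rf(x)|$. Both are constant on $J_r(x)$. For $|f|\le1$, $m\ge0$ and $2\le\varrho<\infty$,
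\begin{equation}\label{sq}
\int\Big(\sum_r(\alpha_r^mf)^2\Big)^{\varrho/2}\lesssim_\varrho(m+1)^{\varrho/2}\|f\|_2^2 .
\end{equation}
For $\varrho=2$ this follows from the orthogonality of the $D_r$ and the standard bound $\sum_r\|\E_r(f(\cdot+2^r)-f)\|_2^2\lesssim\|f\|_2^2$. Applying that case to $f\one_{3J}$ gives a Carleson condition on each dyadic $J$. The John--Nirenberg inequality then gives the other exponents.

Set
$$o_i(x,t):=f_i(x-t^i)-\E_{is}f_i(x),\qquad O_i(x,t):=\E_{is-m}f_i(x-t^i)-\E_{is}f_i(x),$$
$$R_s^Q:=\int o_1o_2\,e(Q)K_s\,dt,\qquad R_s^{Q,m}:=\int O_1O_2\,e(Q)K_s\,dt .$$
Note that $|R_s^{Q,m}|\lesssim\alpha^m_sf_1\cdot\alpha_{2s}^mf_2$.

\begin{lemma}\label{crude}
For $\La\ge1$ we have $\sum_s\big\|\sup_{\|Q\|_s\le\La}|R_s^Q-R_s^{Q,m}|\big\|_1\lesssim\La^2\,2^{-\sigma m}\nu$.
\end{lemma}

\begin{proof}
With $h_i=(1-\E_{is-m})f_i$ we have $o_1o_2-O_1O_2=h_1(x-t)o_2+O_1h_2(x-t^2)$. Sort the points $x$ by the positions modulo $3$ of $J_s(x)$ and $J_{2s}(x)$. On each class, $o_i=u_i(x-t^i)$ and $O_i=\E_{is-m}u_i(x-t^i)$, where $u_i=\sum_J(f_i-\avg_Jf_i)\one_{3J}$ is a sum over every third dyadic interval of length $2^{is}$.

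Since $\|D_ru\|_{(2^{r+k})}\lesssim2^{-\sigma k}\|D_ru\|_2$, the $(2^{is})$-norms of $u_i$ and $\E_{is-m}u_i$ are
$$\lesssim\|\alpha_{is}^0f_i\|_2+\sum_{k\ge1}2^{-\sigma k}\|D_{is-k}f_i\|_2 .$$
That of $h_i$ is $\lesssim\sum_{k>m}2^{-\sigma k}\|D_{is-k}f_i\|_2$. Now use \eqref{sm}, Cauchy--Schwarz in $s$, and \eqref{sq}.
\end{proof}

\noindent\textbf{3.4. Active polynomials and tops.} We say that $\Phi\in\V_i$ is \emph{$(\ep,\La)$-active} for $f_i$ on a dyadic interval $J$ if $|\int f_i\,e(-\Phi)\psi|\ge\ep|J|$ for some $\psi$ as in \eqref{vdc}.

A \emph{top} for $f_i$ is a pair $\tau=(J_\tau,\Phi_\tau)$, where $J_\tau$ is dyadic, $|J_\tau|\le2^{2S}$ and $\Phi_\tau\in\V_i$. It lies \emph{over} $(x,s)$ if $|J_\tau|\ge2^{is}$ and $5J_{is}(x)\subset15J_\tau$. It then lies over $(x,s')$ for all $s'\le s$.

The \emph{overlap} of a family of tops is $\sup\sum_\tau\one_{15J_\tau}$. A family of overlap $N$ splits into $N$ \emph{rows}, in each of which the intervals $15J_\tau$ are disjoint. To a row we attach the \emph{row function} $\tilde f_i:=\sum_\tau e(-\Phi_\tau)f_i\one_{15J_\tau}$. If two tops with phases $\Phi=(\Phi_1,\Phi_2)$ lie over $(x,s)$, then their row functions satisfy
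\begin{equation}\label{row}
T_s^{Q_x}(f_1,f_2)(x)=T_s^{Q_x+\Phi^x}(\tilde f_1,\tilde f_2)(x).
\end{equation}

\begin{lemma}\label{tops}
Let $0<\ep<1$, $\La\ge1$ and $N\in\mathbb N$. There are a family of tops for $f_i$ of overlap at most $N$ and a set $\Omega$, with $|\Omega|\lesssim\ep^{-2}\nu/N$, such that the following holds. If $\Phi$ is $(\ep,\La)$-active on $J\not\subset\Omega$, where $2^{-2S}\le|J|\le2^{2S}$, then some top satisfies
$$|J_\tau|\ge|J|,\qquad 5J\subset15J_\tau,\qquad\|\Phi-\Phi_\tau\|_J\le\La N^d .$$
\end{lemma}

\begin{proof}
Go through the intervals $J$ in order of decreasing length. Select active pairs $(J,\Phi)$ for as long as both conditions below can be met:
\begin{itemize}
\item $\|\Phi-\Phi_\tau\|_J>\La N^d$ for every earlier $\tau$ with $5J_\tau\cap5J\ne\emptyset$;
\item the overlap stays at most $N$.
\end{itemize}
The process is finite. Choose the test functions $\psi_\tau$ so that the integrals defining activity are positive. Each $5J_\tau$ meets at most $N$ earlier ones, and by \eqref{vdc} each corresponding inner product is $O(|J_\tau|/N)$. Hence
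$$\ep\sum_\tau|J_\tau|\le\|f_i\|_2\Big\|\sum_\tau e(-\Phi_\tau)\psi_\tau\Big\|_2\lesssim\nu^{1/2}\Big(\sum_\tau|J_\tau|\Big)^{1/2}.$$
So $\sum|J_\tau|\lesssim\ep^{-2}\nu$. Put $\Omega=\{\sum\one_{45J_\tau}\ge N\}$. An active pair that fails the second condition has $J\subset\Omega$. One that fails the first, or is selected, has the required top.
\end{proof}

\section{\bf Elaborating on the key result}

The key estimate concerns a single scale. Let $a,b$ be powers of $2$, and let $I$ be a dyadic interval of length $\max(a,b)$. In Theorem \ref{one} and in Section 5 we use the rescaled notation
$$T(f,g)(x)=\int f(x-at)\,g(x-bt^2)\,e(Q_x(t))K(t)\,dt,$$
with $\Phi^x(t)=\Phi_1(x-at)+\Phi_2(x-bt^2)$ and $\|\cdot\|=\|\cdot\|_0$. Here $Q_x$ is any measurable family of polynomials of degree at most $d$. We write $J^1(x)$ and $J^2(x)$ for the dyadic intervals of lengths $a$ and $b$ that contain $x$.

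\begin{theorem}\label{one}
There are $c,\gamma>0$ such that the following holds for all large $\La$, all $\La^{-c}\le\ep\le1$ and all $|f_1|,|f_2|\le1$. For $x\in I$ outside a set of measure $\La^{-c}|I|$, if $\|Q_x\|\le\La$ and $|T(f_1,f_2)(x)|\ge\ep$, then there is $\Phi\in\V_1\times\V_2$ such that
$$\|Q_x+\Phi^x\|\le\La^{1-\gamma}$$
and each $\Phi_i$ is $(c\ep,\La^{1-\gamma})$-active for $f_i$ on $J^i(x)$.
\end{theorem}

We prove this in Section 5. Its iteration gives the statement that we will actually use.

\begin{theorem}\label{all}
For $0<\ep<\frac12$ there are families of tops for $f_1$ and $f_2$, of overlap at most $\ep^{-C}$, and a set $\Omega$ with $|\Omega|\lesssim\ep\nu$, such that the following holds. If $x\notin\Omega$ and $|T_s^{Q_x}(f_1,f_2)(x)|\ge\ep$, then some pair of tops over $(x,s)$ satisfies $\|Q_x+\Phi^x\|_s\le\ep^{-C}$.
\end{theorem}

\begin{proof}
Fix $0<\theta<\min(c/9,\gamma/4d)$ and a large $C_0$. Define $\La_0=\ep^{-C_0}$ and $\La_{k-1}=\La_k^{1-\gamma/2}$. Let $(A_k)$ be the conclusion of the theorem with overlap $\La_k^\theta$, tolerance $\La_k$ and some exceptional set $\Omega_k$.

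Since $Q_x$ takes finitely many values, $(A_k)$ holds for large $k$ with $\Omega_k=\emptyset$: take all dyadic intervals of length $2^{2S}$, with the zero phase. We show that $(A_k)$ implies $(A_{k-1})$, with
$$|\Omega_{k-1}\setminus\Omega_k|\lesssim\ep^{-2}\La_{k-1}^{-\theta}\nu .$$
These measures sum to $O(\ep\nu)$, so $(A_0)$ is the theorem.

Write $\La=\La_k$. Fix one of the at most $\La^{2\theta}$ pairs of rows. Consider the $(x,s)$ with $|T_s^{Q_x}(f_1,f_2)(x)|\ge\ep$ that are served by tops of these rows, and put $Q=Q_x+\Phi^x$, so that $\|Q\|_s\le\La$.

\smallskip
\noindent\textbf{Claim.} \textit{For $x$ outside a set of measure $O(\La^{-c/3}\nu)$ and each such $s$, there is $\Psi\in\V_1\times\V_2$ with $\|Q+\Psi^x\|_s\lesssim\ep^{-d}\La^{1-\gamma}$ such that each $\Psi_i$ is $(c'\ep,\La^{1-\gamma})$-active for $\tilde f_i$ on $J_{is}(x)$.}

\smallskip
Granting this, $\Phi_i+\Psi_i$ is active for $f_i$. Lemma \ref{tops} with $N=\lfloor\La_{k-1}^\theta\rfloor$ then gives $(A_{k-1})$, because $(\ep^{-d}+\La^{d\theta})\La^{1-\gamma}$ is much smaller than $\La_{k-1}$.

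\smallskip
\noindent\textbf{Proof of the Claim.} We work with $\tilde f_1,\tilde f_2$, using \eqref{row}. Let $\delta=\La^{-c/4}$, which is much smaller than $\ep$. Take $m\simeq\log\La$ so large that, by Lemma \ref{crude}, $|R_s^Q-R_s^{Q,m}|\le\La^{-1}$ for all $s$ outside a set of measure $O(\nu/\La)$. By \eqref{sq}, the intervals $J_{is}(x)$ on which $\alpha_{is}^m\tilde f_i>\delta$ have total length $O(m\delta^{-2}\nu)$. Applying Theorem \ref{one} on all of them therefore costs a set of measure $O(m\La^{-c/2}\nu)$.

\textit{Case 1: $\alpha^m_{ws}\tilde f_w(x)>\delta$.} Apply Theorem \ref{one} on $J_{ws}(x)$, with $a=2^s$ and $b=2^{2s}$.

\textit{Case 2: $\alpha^m_{ws}\tilde f_w(x)\le\delta$.} Then $|R_s^Q|\lesssim\delta$. Moreover, for either $i$,
\begin{equation}\label{lin}
\Big|\int o_i\,e(Q)K_s\,dt\Big|\lesssim\alpha^m_{is}\tilde f_i(x)+\La2^{-m},
\end{equation}
because $(1-\E_{is-m})\tilde f_i$ has mean zero on intervals of length $2^{is-m}$. Hence
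$$T_s^Q(\tilde f_1,\tilde f_2)(x)=\E_{ws}\tilde f_w(x)\int\tilde f_n(x-t^n)\,e(Q)K_s\,dt+O(\delta),$$
and both factors are $\gtrsim\ep$ in modulus. In particular $\Psi_w=0$ is active. It remains to find $\Psi_n$.

If $n=1$, take $\Psi_1(u)=-Q(x-u)$.

If $n=2$ and $\alpha_{2s}^m\tilde f_2(x)\le\delta$, then \eqref{lin} gives $|\E_{2s}\tilde f_2(x)|\gtrsim\ep$ and $|\int e(Q)K_s|\gtrsim\ep$. So $\|Q\|_s\lesssim\ep^{-d}$ by \eqref{vdc}, and we take $\Psi_2=0$.

If $n=2$ and $\alpha_{2s}^m\tilde f_2(x)>\delta$, apply Theorem \ref{one} on $J_{2s}(x)$ to the pair $(1,\tilde f_2)$, with $a=b=2^{2s}$. The first polynomial it yields is active for the constant function. By \eqref{vdc} its oscillation is $O(\ep^{-d}\La^{1-\gamma})$, so it can be dropped. The second polynomial is $\Psi_2$.
\end{proof}

\section{\bf Discretization of a single scale}

Let $0<\ka<\frac12$. In this section and in the Appendix we use the following language.
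\begin{itemize}
\item A number is \emph{substantial} if its modulus is at least $\ka^{O(1)}$. A set is substantial if its measure is; subsets of $I$, $J^1(x)$ or $J^2(x)$ are measured relative to that interval.
\item $A\approx B$ means $|A-B|\le\ka^{-O(1)}$.
\item An error is \emph{negligible} if it is at most $\ka^C$, with $C$ as large as the argument requires.
\end{itemize}
All implicit exponents depend only on $d$ and on the exponents in the hypotheses.

Let $X\subset[-\ka^{-O(1)},\ka^{-O(1)}]$ and $v:X\to\R$. We write $v\in\Hc_r(X)$ if there are a function $|\phi|\le1$, supported in $[-\ka^{-O(1)},\ka^{-O(1)}]$, and real polynomials $P_y$ of degree at most $r$, such that
$$\int\phi(y)\,e\big(y\,v(t)-P_y(t)\big)\,dy\quad\text{is substantial for every }t\in X .$$
No bound on $v$ or on the coefficients of $P_y$ is assumed. The next lemma is proved in the Appendix.

\begin{lemma}\label{alg}
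Let $X$ be substantial, and let $r$ be bounded.

\textup{(a)} Let $v_1,v_2\in\Hc_r(X)$ and $v\approx c_1v_1+c_2v_2+P$, where $P$ is a polynomial of degree at most $r$ and $\ka^{O(1)}\le|c_i|\le\ka^{-O(1)}$. Then $v\in\Hc_r(X')$ for some substantial $X'\subset X$.

\textup{(b)} If $v(t)$ and $t\,v(t)$ both belong to $\Hc_r(X)$, then $v\approx P$ on a substantial subset of $X$, for some polynomial $P$ of degree at most $r$.
\end{lemma}

Fix a smooth even function $p_0$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $p_1(\xi)=p_0(\xi)-p_0(2\xi)$, and let $P^i_\La$ be the multiplier operator with symbol $p_i(b\xi/\La)$.

\begin{proposition}\label{packets}
There are $\gamma_1>0$ and $C_1$ with the following property. Let $\La\ge\ka^{-C_1}$, $|f|,|g|\le1$, $E\subset I$ and $i\in\{0,1\}$. Suppose that $\|Q_x\|\le\La$ on $E$ and
$$\int_E|T(f,P^i_\La g)|\ge\ka|I| .$$
Then $\|Q_x+\Phi^x\|\le\La^{1-\gamma_1}$ on a substantial subset of $E$, where $\Phi_1\in\V_1$ depends only on $J^1(x)$ and $\Phi_2\in\V_2$ depends only on $J^2(x)$. If $i=1$, then moreover $\sup_E\|Q_x\|\ge\ka^{O(1)}\La$.
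\end{proposition}

The proof occupies Subsections 5.1--5.4. Put $\gamma_0=\sigma/20$, and let $\rho$ be a power of $2$ comparable to $\La^{-1+\gamma_0}$. We take $C_1$ so large that $\La^{-\gamma_0}$ is negligible. Then $\La\rho^2$ is negligible as well, so phases of size $\La$ are linear at scale $\rho$.

Write $P=P_\La^i$. Choose $\omega(x)$, unimodular on $E$ and zero elsewhere, and set $G(x,t)=\omega(x)e(Q_x(t))K(t)$, in such a way that the functional
$$B(h):=\frac1{|I|}\iint f(x-at)\,h(x-bt^2)\,G(x,t)\,dt\,dx=:\frac1{|I|}\int h\,g^*$$
satisfies $B(Pg)\ge\ka$. The function $g^*$ is bounded and supported in $3I$.

\medskip
\noindent\textbf{5.1. First step: passing to wave packets.} Let $h=P^2\overline{g^*}$. It is bounded, has Lipschitz constant $O(\La/b)$, and $B(h)=\|Pg^*\|_2^2/|I|\gtrsim\ka^2$.

Average the $t$-integral over shifts of size at most $\rho$ and apply Cauchy--Schwarz. This compares the integrand at $t$ and at $t+k$, with $|k|\le\rho$. Take a smooth partition of unity $\zeta_l(t)$ at scale $\delta=\La^{-2\gamma_0}$, with $t_l$ a point of the support of $\zeta_lK$. On that support, replace $(t+k)^2$ by $t^2+2t_lk$ inside $h$, freeze $Q_x(t+k)-Q_x(t)$ at $t=t_l$, and replace $K(t+k)$ by $K(t)$. The error is $O(\La\rho\delta)$, which is negligible. Hence
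$$\avg_{|k|\le\rho}\ \sum_l\frac1{|I|}\int_I\Big|\int f_k(x-at)\,h_{k,l}(x-bt^2)\,\zeta_l(t)K(t)^2\,dt\Big|\,dx$$
is substantial, where $f_k=f(\cdot-ak)\bar f\,\one_{5I}$ and $h_{k,l}=h(\cdot-2bt_lk)\bar h\,\one_{5I}$.

By \eqref{sm}, we may replace $h_{k,l}$ by its convolution with a bump of width $b\delta^{4/\sigma}$, at the cost $O(\delta)$. Let $L$ run over the dyadic intervals of length $\rho b$, which is much smaller than this width. Up to a negligible error, the $L^1$ norm of the convolution is bounded by $\sum_L|\int_Lh_{k,l}|$. So, for a substantial proportion of the intervals $L\subset5I$, the quantity
$$\avg_{|y|\le2\rho b}\Big|\avg_{v\in L}h(v+y)\overline{h(v)}\Big|$$
is substantial. By Plancherel's theorem in $y$, the function $h\one_L$ has a Fourier coefficient of size at least $\ka^{O(1)}|L|$.

On $\one_L\,e(\eta v/b)$, the operator $P^2$ acts as multiplication by $p_i(\eta/\La)^2$, up to an error of $L^1$ norm $O(b/\La)$. We thus obtain a substantial union $V$ of intervals $L$, and a function $g_0$ supported on $V$, such that for each $L\subset V$
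\begin{equation}\label{wp}
g_0(v)=c_L\,e(\eta_Lv/b)\ \text{ on }L,\qquad \int_Lg_0\,g^*\ge\ka^{O(1)}|L| .
\end{equation}
Here $|c_L|=1$ and $\eta_L/\La\in\operatorname{supp}p_i$. Write $\eta(v)=\eta_L$ for $v\in L$. By \eqref{wp}, $B(g_0\one_{V'})$ is substantial for \emph{every} substantial union $V'\subset V$ of these intervals.

\medskip
\noindent\textbf{5.2. Second step: the interaction of the packets.} In $B(g_0)$ we remove $f$ by Cauchy--Schwarz along the lines $x-at=\text{const}$. Put
$$v=x-bt^2,\qquad v_\tau=x+a\tau-b(t+\tau)^2,$$
$$Z_\tau(x,t)=g_0(v)\,G(x,t)\,\overline{g_0(v_\tau)\,G(x+a\tau,t+\tau)} .$$
Then $|I|^{-1}\iiint Z_\tau\,d\tau\,dx\,dt$ is substantial. This integral is unchanged if $Z_\tau(x,t)$ is replaced by the average of $Z_\tau(x+by,t+k)$ over $|y|,|k|\le\rho'$. We take $\rho'=\rho\ka^C$ with $C$ large, and discard the points for which $v$ or $v_\tau$ lies within $O(\rho'b)$ of an endpoint of some $L$.

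Let $P_{x,\tau}(t)=Q_x(t)-Q_{x+a\tau}(t+\tau)$, $\eta=\eta(v)$ and $\eta_\tau=\eta(v_\tau)$. For a substantial set of $(\tau,x,t)$ we find that $v,v_\tau\in V$ and that
$$\avg_{|y|,|k|\le\rho'}\tilde\omega(y)\;e\Big(y(\eta-\eta_\tau)-2k\big(t\eta-(t+\tau)\eta_\tau\big)+P_{x+by,\tau}(t+k)\Big)$$
is substantial. Here $\tilde\omega(y)=\omega(x+by)\overline{\omega(x+a\tau+by)}$ does not depend on $t$.

The variables are now separated, and we read this expression in two ways. Put $W=\rho'\eta$ and $U_\tau=\rho'(\eta-\eta_\tau)$, regarded as functions of $t$.

For a substantial set of $y$, the average in $k$ is substantial. The phase is linear in $k$ up to a negligible error, so
$$2\rho'\big(t\eta-(t+\tau)\eta_\tau\big)\approx\rho'P'_{x+by,\tau}(t).$$
Likewise, for a substantial set of $k$, the average in $y$ is substantial. By Fubini's theorem we can fix one $y$ for the first statement and one $k$ for the second, both independent of $t$. So for a substantial set of $(x,\tau)$ there is a substantial set $X_{x,\tau}$ of values of $t$ on which
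\begin{equation}\label{rel}
(t+\tau)U_\tau\approx\tau W+\text{polynomial},\qquad U_\tau\in\Hc_d(X_{x,\tau}).
\end{equation}
The polynomial has degree less than $d$.

By Cauchy--Schwarz, for a substantial set of $x$ we can choose $\tau_1,\tau_2$ such that $\tau_1$, $\tau_2$, $\tau_1-\tau_2$ and $X_{x,\tau_1}\cap X_{x,\tau_2}$ are all substantial. Let $U=U_{\tau_1}/\tau_1-U_{\tau_2}/\tau_2$. Eliminating $W$ from \eqref{rel} gives
$$tU\approx U_{\tau_2}-U_{\tau_1}+\text{polynomial}.$$
By Lemma \ref{alg}(a), both $U$ and $tU$ lie in $\Hc_d$ on a substantial subset. By part (b), $U\approx$ a polynomial on a further substantial subset. The same is then true of $U_{\tau_2}-U_{\tau_1}$, hence of $U_{\tau_1}$, and hence of $W$. We have shown that
\begin{equation}\label{poly}
\rho'\eta(x-bt^2)\approx q_x(t)
\end{equation}
on a substantial set of $(x,t)$, where the $q_x$ are polynomials of bounded degree. We may assume that $t$ has a fixed sign on this set.

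\medskip
\noindent\textbf{5.3. Third step: the use of curvature.} For a substantial proportion of the dyadic intervals $J$ of length $b$, Cauchy--Schwarz gives $x,x'\in J$ with the following properties. The number $k=(x'-x)/b$ is substantial, and \eqref{poly} holds for both points at a substantial set of common values $v=x-bt^2=x'-bt'^2$.

Since $t'^2-t^2=k$, we can write
$$t=\tfrac12(z-k/z),\qquad t'=\tfrac12(z+k/z).$$
Then $q_x(t)-q_{x'}(t')$ is a Laurent polynomial in $z$ that is $\approx0$ on a substantial set. By the Remez inequality, all its coefficients are $\approx0$. The substitution $z\mapsto k/z$ fixes $t'$ and changes the sign of $t$. Hence $q_x(t)\approx q_x(-t)$, and we may replace $q_x$ by its even part, which is a polynomial in $v$.

Thus there is a polynomial $\Phi_2$, depending on $J$, such that
\begin{equation}\label{phi2}
|\eta(v)-b\,\Phi_2'(v)|\le\ka^{-O(1)}/\rho
\end{equation}
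on a substantial subset of $V\cap3J$. By the Remez inequality, $|b\Phi_2'|\le\ka^{-O(1)}\La$ on $3J$. So \eqref{phi2} persists on every $L$ that meets this subset.

Keep only the intervals $J$ in one residue class modulo $10$, and let $V'$ be the union of the corresponding $L$. It is substantial for a suitable class. On each $5J$ we have $g_0\one_{V'}=e(\Phi_2)\psi$, where $|\psi|\le1$ and $\psi$ has total variation at most $\ka^{-O(1)}/\rho$.

\medskip
\noindent\textbf{5.4. Fourth step: identifying the phase.} Only points $x$ in the intervals $5J$ contribute to $B(g_0\one_{V'})$, which is substantial. For them put $P_x(t)=Q_x(t)+\Phi_2(x-bt^2)$.

On a substantial proportion of the dyadic intervals $J'$ of length $a$, we remove $f$ by Cauchy--Schwarz in $u=x-at$ and apply \eqref{vdc}. This gives a point $x'$ and a substantial set of $x\in E\cap J'$ for which the polynomial
$$u\mapsto P_x\big((x-u)/a\big)-P_{x'}\big((x'-u)/a\big)$$
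has oscillation at most $\ka^{-O(1)}/\rho$ on $J'$. With $\Phi_1(u)=-P_{x'}((x'-u)/a)$, this says that
\begin{equation}\label{close}
\|Q_x+\Phi^x\|\le\ka^{-O(1)}/\rho .
\end{equation}

It remains to lower the degrees. Since $d$ is even, the coefficient of $t^{d+1}$ in \eqref{close} comes from $\Phi_1$ alone. It is a multiple of $a^{d+1}\Phi_1^{(d+1)}(x)$. By the Remez inequality, we may replace $\Phi_1$ by its Taylor polynomial of degree $d$ at the center of $J'$ and keep \eqref{close}. The coefficients of $t^{2l}$ with $2l>d$ then show that $\Phi_2$ may be replaced by its Taylor polynomial of degree $d/2$, taken at one admissible point of $J^2(x)$. This proves the first assertion, with $\gamma_1=\gamma_0/2$.

Finally let $i=1$, and put $A=\sup_E\|Q_x\|+1/\rho$. The coefficient of $t$ in \eqref{close} and the Remez inequality give $\|\Phi_1\|_{J^1(x)}\le\ka^{-O(1)}A$. Hence $\|\Phi_2\|_{J^2(x)}\le\ka^{-O(1)}A$ as well. On the other hand $|\eta|\ge\La/2$, so \eqref{phi2} gives $\|\Phi_2\|_{J^2(x)}\gtrsim\La$. Therefore $A\ge\ka^{O(1)}\La$. Since $1/(\rho\La)$ is negligible, the second assertion follows. \qed

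\medskip
\noindent\textbf{5.5. Proof of Theorem \ref{one}.} Let $\theta=\gamma_1/10$. Apply the second assertion of Proposition \ref{packets} to $P^1_\lambda$, for $\lambda=2^k\La^{1+\theta}$ with $k\ge1$, and sum. We get $c_1>0$ such that
\begin{equation}\label{hf}
\int_E\big|T(f,g)-T(f,P^0_{\La^{1+\theta}}g)\big|\lesssim\La^{-c_1}|I|\quad\text{if }\|Q_x\|\le\La\text{ on }E .
\end{equation}

Let $c$ be much smaller than $c_1$ and $1/C_1$, and put $\ka=\La^{-c}$. Suppose that the set $E$ of points violating the theorem has measure greater than $\ka|I|$. By \eqref{hf}, Proposition \ref{packets} applies with $i=0$ at frequency $\La^{1+\theta}$. It gives a substantial $E'\subset E$ on which
$$\|Q_x+\Phi^x\|\le\La':=\La^{(1+\theta)(1-\gamma_1)} .$$

Restrict $J^1(x)$ and $J^2(x)$ to fixed residue classes modulo $7$, keeping $E'$ substantial. Set $\tilde f_i=e(-\Phi_i)f_i$ on the intervals $7J^i(x)$, $x\in E'$, and $\tilde f_i=0$ elsewhere. Apply \eqref{hf} to $\tilde f_1,\tilde f_2$ with the phases $Q_x+\Phi^x$, and let $\La''=\La'^{1+\theta}\le\La^{1-\gamma_1/2}$. For some $x\in E'$ we get
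$$\Big|\int\tilde f_1(x-at)\,(P^0_{\La''}\tilde f_2)(x-bt^2)\,e\big(Q_x(t)+\Phi^x(t)\big)K(t)\,dt\Big|\ge\ep/2 .$$

This integral pairs $\tilde f_1$ with a bounded function of variation $O(\La'')$ supported in $3J^1(x)$. After transposing $P^0_{\La''}$ and discarding a negligible tail, it also pairs $\tilde f_2$ with such a function supported in $5J^2(x)$. So both $\Phi_i$ are active, and $x$ satisfies the theorem with $\gamma=\gamma_1/3$. This contradicts $x\in E$. \qed

\section{\bf The proof of the main theorem}

Theorem \ref{all} reduces the operator, apart from a few scales at each point, to unmodulated sums $\sum_sT_s^0$ acting on row functions. There are many rows, so we need estimates whose exceptional sets are very small.

\begin{proposition}\label{tree}
Let $0<\theta\le\frac1{100}$ and $K_0\ge1$. There is an integer $L_0$ with the following property. Let $j\ge40$, $m=L_0j$ and $A_1,A_2\in[2^{-j},1]$. For $x$ outside a set of measure $O(2^{-K_0j}\nu)$, and for every interval $\mathcal I$ of scales on which $|s|>10m$, the sum $\Sigma=\sum_{s\in\mathcal I}T^0_s(f_1,f_2)(x)$ obeys the following bounds.

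\textup{(i)} $|\Sigma|\lesssim2^{3\theta j}A_1A_2$, provided that $Mf_i(x)\le A_i$ for $i=1,2$ and $\M(Mf_1,Mf_2)(x)\le2^{\theta j}A_1A_2$.

\textup{(ii)} $|\Sigma|\lesssim2^{-j/20}$, provided that $|T_s^0(f_1,f_2)(x)|\le2^{-j/4}$ on $\mathcal I$ and one index $i$ is \emph{quiet}. This means that, for all $s\in\mathcal I$, we have $|\avg_Jf_i|\le2^{-j/4}$ for every dyadic $J$ of length at least $2^{is-j/4}$ whose parent meets $3J_{is}(x)$.

The constants depend on $\theta$ and $K_0$.
\end{proposition}

\begin{proof}
Call $h$ \emph{tame of size $Z$} if $\|h\|_\varrho\lesssim_\varrho m^CZ(2^{3j}\nu)^{1/\varrho}$ for all large $\varrho$. Then $|h|\le2^{\theta j}Z$ outside an admissible exceptional set. We discard such sets without further comment.

Since $K$ is odd, $\int f_2(x-t^2)K_s(t)\,dt=0$. Therefore
$$T_s^0(f_1,f_2)=\E_{2s}f_2\cdot(f_1*K_s)+R_s^0 .$$

\smallskip
\noindent\textbf{The paraproduct.} Let $\Pi(f,g)$ be the supremum over $\mathcal I$ of $|\sum_{s\in\mathcal I}\E_{2s}g\cdot(f*K_s)|$. We first show that
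\begin{equation}\label{para}
\|\Pi(f,g)\|_\varrho\lesssim\|f\|_{2\varrho}\|g\|_{2\varrho},\qquad 2\le\varrho<\infty .
\end{equation}
Put $u_k=\sum_sD_{s+k}(f*K_s)$. By Plancherel's theorem, $\|u_k\|_2\lesssim2^{-c|k|}\|f\|_2$. By the inequalities of Burkholder, Stein and Littlewood--Paley, $\|u_k\|_p\lesssim\|f\|_p$ for $1<p<\infty$. Interpolation gives geometric decay in every $L^p$. So it suffices to treat $\sum_s\E_{2s}g\cdot D_{s+k}u_k$ uniformly in $k$.

For $s>k$ this is a martingale transform of $u_k$. For $s<k$, summation by parts turns it into two boundary terms and
$$-\sum_s\E_{s+k+1}u_k\cdot(\E_{2s}g-\E_{2s+2}g),$$
which is a martingale transform of $g$. The term $s=k$ and the boundary terms are bounded by $Mg\cdot Mu_k$. The inequalities of Burkholder and Doob now give \eqref{para}.

Next we stop the functions. In case (i), the stopping intervals for $f_i$ are the maximal dyadic intervals on which $\avg|f_i|>3A_i$. In case (ii) we stop only the quiet function, at the maximal dyadic intervals having a child on which $|\avg f_i|>2^{-j/4}$. Let $g_i$ be $f_i$ with its values on each stopping interval replaced by their mean, and let $b_i=f_i-g_i$. The following facts hold for the points and scales in question.
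\begin{itemize}
\item In case (i), $|g_i|\le6A_i$, and the stopping intervals that meet $3J_{is}(x)$ are shorter than $2^{is}$.
\item In case (ii), $|g_i|\le2^{-j/4}$ for the quiet index, and those stopping intervals are shorter than $2^{is-j/4+1}$.
\end{itemize}
The stopping intervals $J$ have total length $O(2^j\nu)$. By the Fefferman--Stein inequality, the function $\mathfrak M:=\sum_J(M\one_J)^{1+\theta/L_0}$ is tame of size $1$.

We have $\E_{2s}b_2(x)=0$. By cancellation,
$$|b_1*K_s(x)|\lesssim\sum_{J\subset3J_s(x)}(2^{-s}|J|)^2\avg_J|f_1| .$$
Summed over $s\in\mathcal I$, this is $O(A_1\mathfrak M(x))$ in case (i) and $O(2^{-j/8}\mathfrak M(x))$ in case (ii). By \eqref{para}, $\Pi(g_1,g_2)$ is tame of size $A_1A_2$, respectively $2^{-j/4}$. So the paraproduct obeys the stated bounds.

\smallskip
\noindent\textbf{The remainder as a martingale.} Write $R_s=R_s^{0,m}$, $\alpha_i=\alpha^m_{is}f_i$ and
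$$d_s=(\E_{ns-3m}-\E_{ns+3m})R_s .$$
If $x,x'$ lie in one dyadic interval of length $2^{is-3m}$, then $O_i(x,\cdot)-O_i(x',\cdot)$ has norm $O(2^{-m}\alpha_i)$ in $L^2(|K_s|dt)$. Indeed, a step function is being shifted by a fraction $2^{-2m}$ of its step. Hence $R_s$ varies by $O(2^{-m}\alpha_1\alpha_2)$ on dyadic intervals of length $2^{ns-3m}$.

On a dyadic interval $L$ of length $2^{ns+3m}\le2^{ws-3m}$, the same remark lets us freeze $x$ in $O_w$. The integral of $O_n(\cdot,t)$ over $L$ is the difference of the integrals of $\E_{ns-m}f_n-\avg_Lf_n$ over two intervals of length at most $2^{ns}$, at the ends of $L$. By Cauchy--Schwarz,
$$|\E_{ns+3m}R_s|\lesssim2^{-m}\alpha_w\big(\E_{ns+3m}\alpha_n+\alpha^{4m}_{ns+3m}f_n\big).$$
Combine these bounds with \eqref{sq} and Lemma \ref{crude}, and take $L_0$ large. Outside an admissible set we get
\begin{equation}\label{err}
\sum_{|s|>10m}\Big(|R_s^0-R_s|+|R_s-d_s|+\big||R_s|-\E_{ns-3m}|R_s|\big|\Big)\le2^{-2j}.
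\end{equation}

\smallskip
\noindent\textbf{The remainder in case (ii).} Let $\delta=2^{-j/12}$. Quietness gives $|\E_{2s}f_2\cdot(f_1*K_s)|\lesssim2^{-j/4}$ at $x$, so $|R_s^0(x)|\lesssim2^{-j/4}$ on $\mathcal I$. By \eqref{sq}, at most $\delta^{-2}2^{2\theta j}$ scales have $\alpha_w(x)>\delta$. Together they contribute $O(2^{2\theta j}\delta)$.

For the other scales we use \eqref{err} and estimate $\sum_s\one_{\{\alpha_w\le\delta\}}d_s$. The indicator is constant on intervals of length $2^{ws}$. So, along each residue class of $s$ modulo $6m$, the terms are martingale differences. They are $O(\delta(\alpha_n+\E_{ns+3m}\alpha_n))$. By \eqref{sq} and the inequalities of Burkholder and Stein, the maximal partial sum is tame of size $\delta$. This proves (ii).

\smallskip
\noindent\textbf{The remainder in case (i).} Write $\beta_i=\beta^m_{is}f_i$. The change of variables $(x,t)\mapsto(x-t,x-t^2)$ has Jacobian comparable to $\max(1,2^s)$ on the support of $K_s$. It gives
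$$\E_{ns}|R_s|\lesssim\beta_1\beta_2 .$$
At the points in question $\beta_i\lesssim A_i$, and so $\beta_i^2\lesssim(\alpha_{is}^mg_i)^2+A_i\,\beta^m_{is}b_i$. Moreover
$$\beta^m_{is}b_i(x)\lesssim A_i\sum_J2^{-is}|J|,$$
where $J$ runs over the stopping intervals in $3J_{is}(x)$ that are longer than $2^{is-m}$. The sum of this over $s$ is $O(2^{\theta j}A_i\mathfrak M(x))$. Together with \eqref{sq} for $g_i/6A_i$, this shows that
$$\sum_s\beta_1\beta_2\le Z:=C\,2^{2\theta j}A_1A_2 .$$
The hypotheses also give $|R_s(x)|\le Z$ for all $s$.

Let $r_s=\min(\E_{ns-3m}|R_s|,Z)$ where the sum of $\beta_1\beta_2$ over the scales $s'\ge s$ is at most $Z$, and let $r_s=0$ elsewhere. This condition depends only on $J_{ns}(x)$. For nonnegative adapted sequences, the $L^\varrho$ norm of the sum is controlled by those of the sum of the conditional expectations and of the largest term \cite[\S21]{Bu}. Applying this along residue classes modulo $3m$ gives
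$$\Big\|\sum_sr_s\Big\|_\varrho\lesssim m\Big(\Big\|\sum_s\E_{ns}r_s\Big\|_\varrho+\|\sup_sr_s\|_\varrho\Big).$$
Both functions on the right are $O(Z)$, and by \eqref{sq} both have integral $O(m\nu)$. So $\sum r_s$ is tame of size $Z$. In view of \eqref{err}, this proves (i).
\end{proof}

\noindent\textbf{Proof of the Main Theorem.} Let $\mu>0$, and set
$$\mu_i=|F_i|/\mu,\qquad A_i=\min(1,\mu_i),\qquad\Delta=\max(2,\mu_1^{\pm1},\mu_2^{\pm1}).$$
The restricted weak type estimate amounts to the bound
\begin{equation}\label{goal}
|U(f_1,f_2)|\lesssim\mu_1^{1/p}\mu_2^{1/q}\quad\text{outside a set of measure }O(\mu).
\end{equation}
Choose $\theta$ so that $120\,\theta\le\min(\frac1p,1-\frac1p,\frac1q,1-\frac1q)$, and let $j_0=\lceil40\log_2\Delta\rceil$.

Apply the bound for $\M$ with the $i$-th reciprocal exponent equal to $1-\theta$ if $\mu_i\le1$, and equal to $\theta$ otherwise. Outside a set of measure $O(\mu)$ we then have
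\begin{equation}\label{maxs}
M\one_{F_i}\le A_i,\qquad\M(M\one_{F_1},M\one_{F_2})\le2^{\theta j_0}A_1A_2 .
\end{equation}

\smallskip
\noindent\textbf{The levels.} For $j\ge j_0$, the \emph{tops of level $j$} are those of Theorem \ref{all} with $\ep=2^{-j}$, together with those of Lemma \ref{tops} with $(\ep,\La,N)=(2^{-j},2,2^{3j})$. Fix an integer $L$, depending only on $d$, such that $2^{Lj}$ is much larger than all the overlaps and tolerances at level $j$. The exceptional sets have total measure $O(2^{-j_0}\nu)=O(\mu)$, and we discard them.

Let $\sigma_j(x)$ be the largest $s$ for which some pair of level $j$ tops over $(x,s)$ satisfies $\|Q_x+\Phi^x\|_s\le2^{Lj}$. If there is none, put $\sigma_j(x)=-\infty$. Fix such a pair, with phases $\Phi$, for each $x$ and $j$. Define
$$\mathcal I_j(x)=\big\{s\in[s_-(x),s_+(x)]:\ \max_{j_0\le j'<j}\sigma_{j'}(x)<s\le\sigma_j(x)\big\},$$
with no lower constraint when $j=j_0$. By Theorem \ref{all},
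\begin{equation}\label{small}
|T_s^{Q_x}(f_1,f_2)(x)|<2^{-j}\quad\text{whenever }s>\sigma_j(x).
\end{equation}
In particular, a scale of $[s_-(x),s_+(x)]$ that lies in no $\mathcal I_j(x)$ contributes nothing.

We will apply Proposition \ref{tree}, with $K_0=2L+1$, to the at most $2^{2Lj}$ pairs of row functions of level $j$. The exceptional sets again have total measure $O(\mu)$.

Remove from $\mathcal I_j(x)$ the $O(j)$ scales with $|s|\le10m$ or $s>\sigma_j(x)-(L+1)j$. At most two intervals $\mathcal I$ remain, and on each of them
$$\sum_{s\in\mathcal I}\|Q_x+\Phi^x\|_s\le2^{1-j}.$$
By \eqref{row}, we may there replace $T_s^{Q_x}(f_1,f_2)$ by $T_s^0(\tilde f_1,\tilde f_2)$ times a unimodular factor independent of $s$. The total error is $O(2^{-j})$.

\smallskip
\noindent\textbf{The level $j_0$.} By \eqref{maxs}, each removed scale contributes $O(2^{\theta j_0}A_1A_2)$. Proposition \ref{tree}(i) handles the rest. The total is
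$$\lesssim2^{3\theta j_0}A_1A_2\lesssim\Delta^{120\theta}A_1A_2\lesssim\mu_1^{1/p}\mu_2^{1/q}.$$

\smallskip
\noindent\textbf{The levels $j>j_0$.} By \eqref{small} at level $j-1$, every term is less than $2^{1-j}$. So the removed scales contribute $O(j2^{-j})$, and the first hypothesis of Proposition \ref{tree}(ii) holds. We now verify quietness.

Let $s_0=\min\mathcal I$. Suppose that each $\Phi_i$, $i=1,2$, is $(2^{1-j},2)$-active for $f_i$ on some dyadic interval containing $x$, of length between $2^{is_0}$ and $2^{2S}$. Lemma \ref{tops} then provides tops of level $j-1$ over $(x,s_0)$ whose phases $\Psi$ satisfy $\|Q_x+\Psi^x\|_{s_0}\le2^{L(j-1)}$. This contradicts $s_0>\sigma_{j-1}(x)$. So one of the phases, say $\Phi_i=\Phi_\tau$, is inactive on all these intervals.

Testing against indicator functions, we find that $\tilde f_i$ satisfies the inequality in the definition of quietness for every $J$ whose parent has length at most $|J_\tau|$.

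To deal with longer intervals, we modify the row function. Split each $15J_{\tau'}$ of the row into $15$ dyadic blocks, and set $\tilde f_i$ to zero on every block where its mean exceeds $2^{-j/4}$ in modulus. By inactivity, the blocks that meet $3J_{is}(x)$ are untouched, so $T_s^0$ is unchanged at $x$ for $s\in\mathcal I$. Now let the parent of $J$ meet $3J_{is}(x)$ and be longer than $J_\tau$. This parent contains a block, so $J$ is not strictly contained in any block. Hence the modified function has mean at most $2^{-j/4}$ in modulus on $J$.

The modification depends only on the row, and it makes $i$ quiet. Proposition \ref{tree}(ii) therefore bounds the contribution of level $j$ by $O(2^{-j/20})$. The sum over $j>j_0$ is
$$\lesssim2^{-j_0/20}\le\Delta^{-2}\le A_1A_2\le\mu_1^{1/p}\mu_2^{1/q}.$$
This proves \eqref{goal}, and with it the Main Theorem. \qed

\section{Remarks}

\noindent\textbf{1) The range of exponents.} The theorem covers the whole open range $1<p,q<\infty$, in which $r$ takes every value greater than $\frac12$. We make no claim at the endpoints.

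\noindent\textbf{2) The role of curvature.} Besides the inequality \eqref{sm} and the bound for $\M$, curvature enters in two decisive places. It produces the variable coefficient $t+\tau$ in \eqref{rel}, which makes Lemma \ref{alg} applicable. It also produces the branch point of $\sqrt{x-v}$, which is exploited in Subsection 5.3. Both disappear for a flat curve, and the argument says nothing about that case.

\noindent\textbf{3) Other curves.} For a curve $(t,\gamma(t))$, the coefficient $t+\tau$ is replaced by $\gamma'(t+\tau)$. An extension to other non-flat curves, or to more inputs, would need a version of Lemma \ref{alg} with several multipliers. We have not proved one.

\section{Appendix}

We prove Lemma \ref{alg}, writing $x$ for the variable. For $v:X\to\R$ let $\Delta_kv(x)=v(x+k)-v(x)$, and use the same symbol for iterated differences when $k$ is a vector. We often pigeonhole as follows: a function that is $\approx0$ on a substantial set is constant, up to a negligible error, on a substantial subset.

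The \emph{spectrum} of a function $\phi$, as in the definition of $\Hc_r$, is the set where $\int\phi(y)e(y\xi)dy$ exceeds a given substantial threshold. By Plancherel's theorem and Lipschitz continuity, it is covered by $\ka^{-O(1)}$ unit intervals. In particular, a function in $\Hc_0$ is $\approx$ a constant on a substantial subset.

\subsection{Closure and differencing}
Membership in $\Hc_r$ passes to subsets. It is preserved by translations, by the scalar multiples allowed in (a), and by adding polynomials of degree at most $r$. By pigeonholing, it survives an error $\approx0$ on a substantial subset.

For a sum $v_1+v_2$, the product of the two defining integrals equals
$$\int e(l\,v_2(x))\int\phi_1(y)\phi_2(y+l)\,e\big(y(v_1+v_2)(x)-P^1_y(x)-P^2_{y+l}(x)\big)\,dy\,dl .$$
By Fubini's theorem, one value of $l$ makes the inner integral substantial for a substantial set of $x$. This proves (a).

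Let $v\in\Hc_r(X)$ with $r\ge1$. There are a function $|\omega|\le1$ and a substantial set $\G$ such that
\begin{equation}\label{dual}
\int_X\omega(x)\,e\big(y\,v(x)-P_y(x)\big)\,dx\quad\text{is substantial for }y\in\G .
\end{equation}
Conversely, \eqref{dual} implies that $v\in\Hc_r$ on a substantial subset. Let $\lambda(y)$ be the coefficient of $x^r$ in $P_y$. Applying Cauchy--Schwarz in $x$ to \eqref{dual} gives the following two facts.

\smallskip
\noindent\textbf{(D1)} \textit{For a substantial set of $(x,k_1,\dots,k_r)$, all points $x+\sum_{i\in A}k_i$ lie in $X$, and $\Delta_kv(x)$ lies in the spectrum of $\one_\G(y)\,e(-r!\,k_1\cdots k_r\,\lambda(y))$.}

\smallskip
\noindent\textbf{(D2)} \textit{There are $k=(k_1,\dots,k_{r-1})$, with all nonempty subsums substantial, and a substantial set $Y$ with $Y+\sum_{i\in A}k_i\subset X$ for every $A$, such that $\Delta_kv\in\Hc_1(Y)$. If $\Delta_kv\approx c\,x+c'$ on a substantial subset of $Y$, then $v-(c/\beta)x^r\in\Hc_{r-1}$ on a substantial subset of $X$, where $\beta=r!\,k_1\cdots k_{r-1}$.}

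\smallskip
Only the last assertion needs comment. The membership $\Delta_kv\in\Hc_1(Y)$ holds with the polynomials $\beta\lambda(y)x$ and with $\phi$ supported in $\G$. After pigeonholing, the hypothesis shows that
$$\int_\G\tilde\phi(y)\,e\big(x(cy-\beta\lambda(y))\big)\,dy$$
is substantial for a substantial set of $x$, for some $|\tilde\phi|\le1$. Square this and integrate in $x$ against a bump. We find that $cy-\beta\lambda(y)\approx$ a constant on a substantial subset of $\G$.

After pigeonholing again, $\lambda(y)=cy/\beta+\lambda_0$ there, up to a negligible error. Substitute this in \eqref{dual} and absorb $e(-\lambda_0x^r)$ in $\omega$. The assertion follows.

\subsection{Reduction to degree one}
We prove (b) in the following form: if $v\in\Hc_r(X)$ and $xv\in\Hc_{r'}(X)$, then $v\approx$ a polynomial of degree at most $r$ on a substantial subset. The case $r=0$ was noted above, and the case $r=1$ is treated in the next subsection.

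For $r\ge2$, take $k$ and $Y$ from (D2). The function $x\Delta_kv$ is a linear combination of translates of $xv$ and of $v$. By (a), it lies in $\Hc_{\max(r,r')}$ on a substantial subset of $Y$. By the case $r=1$, $\Delta_kv\approx$ an affine function on a substantial subset.

By (D2), $v-cx^r\in\Hc_{r-1}$ on a substantial subset of $X$, for some $c$. Also $x(v-cx^r)\in\Hc_{\max(r',r+1)}$ there. Induction on $r$ finishes the proof.

\subsection{The case of degree one}
Let $v\in\Hc_1(X)$ and $xv\in\Hc_{r'}(X)$. By Lusin's theorem, we may assume that $X$ is compact and $v$ is continuous.

\medskip
\noindent\textbf{Step 1: additivity.} We use the following form of the Balog--Szemer\'edi--Gowers theorem \cite[\S5]{Ta}. Let $\Gamma\subset\R^2$ be bounded and measurable, with $\|\one_\Gamma*\one_{-\Gamma}\|_2^2\ge|\Gamma|^3/A$ for some $A\ge2$. Then $\Gamma$ contains a compact set $\Gamma'$ with
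$$|\Gamma'|\ge A^{-O(1)}|\Gamma|,\qquad|4\Gamma'-3\Gamma'|\le A^{O(1)}|\Gamma|,$$
where the multiples denote sumsets. The reference treats open sets, and the measurable case follows by regularity.

Take $\Gamma=\{(x,\xi):x\in X,\ |\xi-v(x)|<1\}$. By (D1) with $r=1$, a substantial set of pairs in $\Gamma\times\Gamma$ have their difference in a set of measure $\ka^{-O(1)}$. So the theorem applies with $A=\ka^{-O(1)}$. Replace $X$ by the projection of $\Gamma'$, and consider the numbers
\begin{equation}\label{six}
v(x_1)+v(x_2)+v(x_3)-v(x_4)-v(x_5)-v(x_6),
\end{equation}
where $x_i\in X$ and $x_1+x_2+x_3=x_4+x_5+x_6$. Any $14$-separated set of these numbers yields disjoint vertical translates of $\Gamma'$ inside $4\Gamma'-3\Gamma'$. Hence they all lie within $14$ of points $\xi_1,\dots,\xi_N$, where $N\le\ka^{-O(1)}$.

Let $\delta=c/N$ with $c$ small. A random $\vartheta\in[0,\delta]$ satisfies, with positive probability,
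$$\operatorname{dist}(\vartheta\xi_l,\mathbb Z)>20\delta\quad\text{for all }l\text{ with }|\xi_l|\ge1/\delta .$$
Restrict $X$ to a substantial compact subset on which $\vartheta v$ modulo $1$ stays in an interval of length $\delta$. Each number \eqref{six} is then within $14$ of some $\xi_l$ with $\operatorname{dist}(\vartheta\xi_l,\mathbb Z)\le17\delta$. So all the numbers \eqref{six} are $\approx0$.

On $Y=X-X$ define $u(y)=\max\{v(x)-v(x'):x-x'=y\}$. Then $v(x)-v(x')\approx u(x-x')$, and
\begin{equation}\label{add}
u(y+y')\approx u(y)+u(y')\quad\text{whenever }y,\,y',\,y+y'\in Y .
\end{equation}

\medskip
\noindent\textbf{Step 2: a Leibniz rule.} On every parallelogram in $X$ we now have
$$\Delta_k\Delta_l(xv)\approx k\,u(l)+l\,u(k),$$
and the right side does not depend on $x$. So (D2) applies to $xv$, with $c=0$, for as long as $r'\ge3$. Passing to a substantial subset of $X$, we may therefore assume that $xv\in\Hc_2$.

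By (D1), for a substantial set of $(k,l)$, the number $k\,u(l)+l\,u(k)$ is $\approx$ a point of a spectrum that depends only on the product $kl$. We may assume that $k$ and $X\cap(X-k)$ are substantial for these pairs. Apply Cauchy--Schwarz in the variables $(k,kl)$. This gives a substantial number $k_0$ and a substantial compact set $\mathcal K$ such that each $k\in\mathcal K$ satisfies
$$k\,u(y)+y\,u(k)\approx k_0\,u(r_ky)+r_ky\,u(k_0),\qquad r_k:=k/k_0,$$
for all $y$ in a substantial set $Z_k$. Equivalently,
\begin{equation}\label{leib}
u(r_ky)\approx r_k\,u(y)+\beta_ky,\qquad\beta_k:=\big(u(k)-r_k\,u(k_0)\big)/k_0 .
\end{equation}

\medskip
\noindent\textbf{Step 3: ring closure.} Call a set \emph{thick} if it contains $Z-Z$ for some substantial set $Z$ of diameter $\ka^{-O(1)}$. The set $Y$ is thick. Averaging over translates shows that the intersection of two thick sets is thick. It also shows that the preimage of a thick set under $y\mapsto ry$ is thick when $|r|\le\ka^{-O(1)}$.

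Call $(r,\beta)$ \emph{good} if $|r|\le\ka^{-O(1)}$ and, on some thick set, $y,ry\in Y$ and $u(ry)\approx r\,u(y)+\beta y$. We record three properties.
\begin{itemize}
\item Each $(r_k,\beta_k)$ is good. This follows from \eqref{leib} and \eqref{add}, on the set $(Z_k-Z_k)\cap Y\cap r_k^{-1}Y$.
\item If $(r,\beta)$ and $(r',\beta')$ are good, then so are $(r\pm r',\beta\pm\beta')$ and $(rr',r\beta'+r'\beta)$. We use this a bounded number of times.
\item If $(r,\beta)$ and $(r,\beta')$ are good, then $\beta\approx\beta'$, because a thick set contains a substantial number.
\end{itemize}

Let $A=\{r_k:k\in\mathcal K\}$, and let $\mathfrak m$ be the image of Lebesgue measure on $A\times A$ under multiplication. By Plancherel's theorem, $|\widehat{\mathfrak m}(\xi)|\le|A|\,|\xi|^{-1/2}$. So $|\widehat{\mathfrak m}|^6$ is the Fourier transform of a function with Lipschitz constant $\ka^{-O(1)}$ and a substantial value at $0$. This function is supported in the set of sums of three elements of $AA-AA$. That set therefore contains an interval $[-\delta',\delta']$ with $\delta'$ substantial.

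We obtain a bounded function $\beta$ on $[-\delta',\delta']$ such that every $(r,\beta(r))$ is good. Consequently
$$|\beta(r+r')-\beta(r)-\beta(r')|\le R=\ka^{-O(1)}$$
whenever all three arguments lie in the interval.

\medskip
\noindent\textbf{Step 4: linearity.} Put $c=\beta(\delta')/\delta'$ and $\beta_0(r)=\beta(r)-cr$. Let $B$ be the supremum of $|\beta_0|$ on $[0,\delta']$, which is finite. For $0\le r\le\delta'/2$, doubling gives $|\beta_0(r)|\le(B+R)/2$. For $\delta'/2<r\le\delta'$ we have $|\beta_0(r)|\le|\beta_0(\delta'-r)|+R$. Hence $B\le3R$, and so $\beta(r)\approx cr$ on $[-\delta',\delta']$.

It follows that $\beta_k-\beta_{k'}\approx c(r_k-r_{k'})$ whenever $k,k'\in\mathcal K$ and $|r_k-r_{k'}|\le\delta'$. By \eqref{leib}, $u(k)\approx c_1k+c_2$ on a substantial subset of $\mathcal K$. Each $X\cap(X-k)$ is substantial, so some $x\in X$ satisfies
$$v(x+k)\approx v(x)+c_1k+c_2$$
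for a substantial set of $k$. Thus $v\approx$ an affine function on a substantial subset of $X$. This completes the proof of Lemma \ref{alg}. \qed

\begin{thebibliography}{99}
\bibitem{BBLV} C. Benea, F. Bernicot, V. Lie and M. Vitturi, \emph{The non-resonant bilinear Hilbert--Carleson operator}, Adv. Math. 458 (2024).
\bibitem{BHL} \'A. B\'enyi, B. Hu and V. Lie, \emph{The bilinear Hilbert--Carleson operator along curves. The purely non-zero curvature case}, preprint, 2025.
\bibitem{BKT} J. Bourgain, N. Katz and T. Tao, \emph{A sum-product estimate in finite fields, and applications}, Geom. Funct. Anal. 14 (2004).
\bibitem{Bu} D. L. Burkholder, \emph{Distribution function inequalities for martingales}, Ann. Probab. 1 (1973).
\bibitem{Ca} L. Carleson, \emph{On convergence and growth of partial sums of Fourier series}, Acta Math. 116 (1966).
\bibitem{Ch} M. Christ, \emph{On implicitly oscillatory quadrilinear integrals}, arXiv:2204.03780.
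\bibitem{CDR} M. Christ, P. Durcik and J. Roos, \emph{Trilinear smoothing inequalities and a variant of the triangular Hilbert transform}, Adv. Math. 390 (2021).
\bibitem{Go} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. 11 (2001).
\bibitem{GK} L. Grafakos and N. Kalton, \emph{Some remarks on multilinear maps and interpolation}, Math. Ann. 319 (2001).
\bibitem{HL} M. Hsu and V. Lie, \emph{On the resonant Carleson--Radon transform in all dimensions. The degree one resonant case}, arXiv:2606.27219.
\bibitem{HuL} B. Hu and V. Lie, \emph{On the curved trilinear Hilbert transform}, arXiv:2308.10706.
\bibitem{Hy} D. H. Hyers, \emph{On the stability of the linear functional equation}, Proc. Nat. Acad. Sci. USA 27 (1941).
\bibitem{Li} X. Li, \emph{Bilinear Hilbert transforms along curves I: the monomial case}, Anal. PDE 6 (2013).
\bibitem{LX} X. Li and L. Xiao, \emph{Uniform estimates for bilinear Hilbert transforms and bilinear maximal functions associated to polynomials}, Amer. J. Math. 138 (2016).
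\bibitem{L1} V. Lie, \emph{On the boundedness of the bilinear Hilbert transform along ``non-flat'' smooth curves}, Amer. J. Math. 137 (2015).
\bibitem{L2} V. Lie, \emph{The polynomial Carleson operator}, Ann. of Math. 192 (2020).
\bibitem{Pe} S. Peluse, \emph{On the polynomial Szemer\'edi theorem in finite fields}, Duke Math. J. 168 (2019).
\bibitem{PY} L. B. Pierce and P.-L. Yung, \emph{A polynomial Carleson operator along the paraboloid}, Rev. Mat. Iberoam. 35 (2019).
\bibitem{SW} E. M. Stein and S. Wainger, \emph{Oscillatory integrals related to Carleson's theorem}, Math. Res. Lett. 8 (2001).
\bibitem{Ta} T. Tao, \emph{Product set estimates for non-commutative groups}, Combinatorica 28 (2008).
\end{thebibliography}

\end{document}
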